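\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convent}[theorem]{Convention}
\numberwithin{equation}{section}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[SRB measures without strong dissipation]{SRB measures for H\'enon-like maps without strong dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of Benedicks--Carleson type in which the Jacobian is not a small parameter. If the corners of a suitable family of Lozi maps are rounded off, then for most parameters the resulting smooth diffeomorphism has SRB measures which attract most of the trapping region. This applies at the classical Lozi parameters $(1.7,0.5)$, and gives polynomial H\'enon maps with Jacobian $-1/2$ and an SRB measure of dimension greater than $1.28$. For every $d<3/2$, it also gives an open set of one-parameter families of area-contracting plane diffeomorphisms which have, with positive probability, an SRB measure of dimension greater than $d$. This solves a problem of Berger and Yoccoz in that range of dimensions.
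\end{abstract}

\maketitle

\section{Introduction}

The attractor observed by H\'enon \cite{He} belongs to a map whose Jacobian has modulus $0.3$, and its dimension is numerically about $1.26$. The rigorous theory concerns a different regime. Benedicks and Carleson \cite{BC} found strange attractors for H\'enon maps with extremely small Jacobian, and Benedicks and Young \cite{BY} constructed their SRB measures. The extensions by Mora--Viana \cite{MV}, Wang--Young \cite{WY}, Takahasi \cite{Ta} and Berger \cite{Be} also treat maps, or return maps, which are close to one-dimensional ones. In particular, the SRB measures which Kiriki, Li and Soma \cite{KLS} found next to a large homoclinic set without SRB measure sit on tiny attractors, whose return maps have Jacobian close to $0$. All these attractors have dimension close to $1$.

Berger and Yoccoz \cite{BeY} point to large dimension as a main obstacle to proving non-uniform hyperbolicity. They ask, for each $d<2$, for an open set of smooth families of plane diffeomorphisms which have, with positive probability on the parameter, an SRB measure whose support has dimension at least $d$. Here an \emph{SRB measure} is an ergodic invariant probability measure with a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds.

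In this paper we fix the Jacobian, and perturb the piecewise affine maps of Lozi \cite{Lo} instead of one-dimensional maps. Lozi maps have invariant cone fields, and their attractors are well understood \cite{Mi,CL}. Rounding off the corner destroys the cone fields and creates a Cantor set of quadratic folds, as in the H\'enon family.

Let $W:\mathbb{R}\to\mathbb{R}$ be a continuous piecewise affine function with slopes $\pm L$ and a finite set $Z\ne\emptyset$ of corners. Let $\psi:\mathbb{R}\to[0,1]$ be a $C^\infty$ function with bounded derivatives, equal to $1$ near $Z$. For $b\ne0$, set
$$\cL_a(x,y)=(y,\,W(y)+a\psi(y)-bx).$$
We call $\{\cL_a\}$ an \emph{admissible Lozi family} if there are a compact set $D$ with $\cL_0(D)\subset\mathrm{Int}\,D$, numbers $1<\lambda<\Lambda$ and an integer $p_0\ge1$ with the following properties.
\begin{enumerate}
\item[(L1)] $\lambda+|b|/\lambda<L<\Lambda-|b|/\Lambda$, \ $|b|\Lambda<1$ \ and \ $(\#Z+1)|b|<\lambda$.
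\item[(L2)] Along any bi-infinite orbit of $\cL_0$ in $D$, the times at which $y\in\mathrm{supp}\,\psi$ are at least $p_0$ apart. Moreover $\omega_++\omega_-<1$, where
$$\omega_+=\frac1{\lambda^{p_0}-1},\qquad\omega_-=\frac1{(\lambda/|b|)^{p_0}-1}.$$
\end{enumerate}
Fix an even $C^\infty$ probability density $\phi$ which is positive exactly on $(-1,1)$, and let $W_w$ be the convolution of $W$ with $w^{-1}\phi(\cdot/w)$. A \emph{$w$-smoothing} of $\{\cL_a\}$ is a family of diffeomorphisms
$$f_a(x,y)=(y,F_a(x,y)),\qquad F_a(x,y)=W_w(y)+a\psi(y)-bx+G(a,x,y),$$
where $G$ is any $C^\infty$ function of $C^2$ norm at most $w$.

Our main results are the following.

\begin{mtheorem}\label{thmA}
For any admissible Lozi family there is $a_0>0$ with the following property. Let $\eta>0$, let $w>0$ be sufficiently small, and let $\{f_a\}$ be a $w$-smoothing. Then there is a set $A\subset[0,a_0]$ of Lebesgue measure at least $(1-\eta)a_0$ such that, for any $a\in A$, every point of $D$ outside a set of area $\eta$ lies in the basin of an SRB measure $\mu$ of $f_a$ with
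$$\chi(\mu)\ge\log\lambda-\eta,\qquad\dim_H\mu\ge1+\frac{\log\lambda}{\log(\lambda/|b|)}-\eta.$$
Here $\chi(\mu)$ is the positive Lyapunov exponent of $\mu$.
\end{mtheorem}

\begin{mcorollary}\label{corB}
There are real polynomials $P_0,P_1$ such that the H\'enon map
$$(x,y)\mapsto(y,\,P_0(y)+aP_1(y)+x/2)$$
has an SRB measure of dimension greater than $1.28$ for a set of parameters $a$ of positive Lebesgue measure. On a fixed trapping region, these maps can be taken arbitrarily $C^0$ close to the Lozi map $(x,y)\mapsto(y,1-1.7|y|+x/2)$.
\end{mcorollary}

\begin{mcorollary}\label{corC}
For any $d<3/2$ there is a non-empty $C^3$ open set of $C^\infty$ one-parameter families of plane diffeomorphisms, area-contracting on a trapping disk, which have in this disk an SRB measure of dimension greater than $d$ for a set of parameters of positive Lebesgue measure.
\end{mcorollary}

The supports of these measures are not uniformly hyperbolic. Indeed, a non-trivial hyperbolic attractor in the plane has bounded complementary components \cite{Pl}, whose union is invariant, and this contradicts area contraction. We do not prove that the SRB measure is unique. The degrees in Corollary \ref{corB} are large, so H\'enon's quadratic example is not covered, and we say nothing about $d\ge3/2$.

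Let us outline the proof. From \cite{BC} we take the idea that the expansion lost at a fold is recovered during a bound period, provided that folds recur slowly. The sum which measures the speed of a fold is the usual one; see \cite{Ts}. Weighing the number of folds against the probability of a bad return is the principle behind \cite{BC} and \cite{PY}. However, we construct neither critical points nor unstable curves. In Section \ref{S3} we define bound periods by a nested Gaussian elimination in the linearized equation. In Section \ref{S4} we show that a fold whose derivative has grown to $u$ returns within distance $u^{-\kappa}$ of a fold with probability about $u^{-\kappa}$. Shallower returns are harmless if $\kappa<1$. In Section \ref{S5} we show that only about $u^{2\theta}$ folds need to be distinguished, where $\theta<1/2$ because $|b|\Lambda<1$. Taking $2\theta<\kappa<1$, we obtain in Section \ref{S6} a positive exponent for most parameters and points. A theorem of Burguet \cite{Bu} then provides the SRB measures.

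\section{Preliminaries}

\subsection{Constants}
Choose $|b|<\beta_0<\beta<1/\Lambda$ and $\sigma_*$ with
$$\beta_0/\lambda<\sigma_*<|b|,\qquad\lambda+\sigma_*<L<\Lambda-\beta_0/\Lambda.$$
Take $a_0>0$ so small that the last two inequalities hold for $L\pm a_0\max|\psi'|$ in place of $L$, and that the trapping property and (L2) hold for all $\cL_a$ with $a\in[0,a_0]$. This is possible by compactness. Put $\omega_0=(1-\omega_+-\omega_-)/4$. Fix $\gamma>1$ with $\beta\Lambda^\gamma<1$, and exponents
$$\theta_1=\frac1{1+\gamma}<\theta<\frac12,\qquad2\theta<\kappa<1,\qquad\kappa_1=\frac{1-\kappa}2.$$
Let $\alpha>0$ be small in terms of all these, and set
$$c=w^\alpha,\qquad\bar c=c\log(1/w).$$
The letter $C$ denotes constants which depend only on the choices made so far, and not on $w$ or $G$.

Given $\eta$, we choose successively a small $\nu>0$, a large integer $n_0$, the objects of Lemma \ref{sparse} below, and a small $c_0>0$. The letter $K$ denotes constants which may depend on these too. Finally $w\to0$, and $o(\cdot)$ refers to this limit. A \emph{dyadic range} is an interval $[2^j,2^{j+1})$.

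\subsection{The linearized equation}
An \emph{orbit} $x$ consists of a parameter $a$ and a sequence with $x_{k+1}=F_a(x_{k-1},x_k)$ and $(x_{k-1},x_k)\in D$. Let $v_k=\partial_yF_a$ and $b_k=-\partial_xF_a$ at this point, and $B(k,j)=b_{k+1}\cdots b_j$. Thus $|B(k,j)|\le\beta_0^{j-k}$. The index $k$ is a \emph{turn} if $\dist(x_k,Z)\le2w$, and is \emph{free} otherwise. Put $M_k=1/w$ at turns, $M_k=1$ at free indices, and $\ell_k=\max\{w,\dist(x_k,Z)\}$.

Primes refer to a second orbit $x'$, and we always write $d_k=x'_k-x_k$ and $\tau=a'-a$. The orbits are \emph{on the same branch} at $k$ if the segment $[x_k,x_k']$ avoids the open $w$-neighborhood of $Z$. Define $r_k$ by
$$d_{k+1}=v_kd_k-b_kd_{k-1}+r_k.$$
If $k$ is a turn of $x$, or the orbits are on the same branch at $k$, then
\begin{equation}\label{rem}
|r_k-\tau\psi(x_k')|\le C(w|\tau|+M_kd_k^2+wd_{k-1}^2).
\end{equation}

Define $P(i,i-1)=0$, $P(i,i)=1$ and $P(i,j+1)=v_jP(i,j)-b_jP(i,j-1)$. Then $P(i,j)=\partial x_j/\partial x_i$ is a tridiagonal determinant, $|P(i,j)|\le\Lambda^{j-i}$, and $P(i,j)=v_iP(i+1,j)-b_{i+1}P(i+2,j)$ for $j>i$. For an interval of integers $I=[i,n)$ with $P(I):=P(i,n)\ne0$, its \emph{scale} is $u(I)=|P(I)|$, and we set
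$$\xi_k=P(i,k),\quad\zeta_k=\frac{P(k+1,n)}{P(I)},\quad U_k=\max_{i\le j\le k}|\xi_j|,\quad s(I)=b_i\zeta_i.$$
Where $\xi_k\neq0$, we also set
$$\sigma_k=b_k\xi_{k-1}/\xi_k,\qquad h_k=b_kd_{k-1}-\sigma_kd_k.$$
So $\sigma_k$ and $s(I)$ are finite-time unstable and stable slopes, and $h_k$ is the displacement across the unstable direction.

The sequences $\xi_k$ and $B(i-1,k)\zeta_k$ solve the homogeneous equation, and $\xi_{k+1}\zeta_k-b_{k+1}\xi_k\zeta_{k+1}=1$. Hence, for $i\le k\le j\le n$,
\begin{align}
P(k+1,j)&=\xi_j\zeta_k-B(k,j)\xi_k\zeta_j,\label{green}\\
d_j&=\xi_jz+B(i-1,j)\zeta_jd_{i-1}+\sum_{i\le k<j}P(k+1,j)r_k,\label{var}
\end{align}
where $z=d_i-s(I)d_{i-1}$. Computing the increments of $b_k(\xi_kd_{k-1}-\xi_{k-1}d_k)$ gives
\begin{equation}\label{wr}
\xi_nh_n=B(m,n)\xi_mh_m-\sum_{m\le k<n}B(k,n)\xi_kr_k.
\end{equation}

\subsection{Orbits away from the corners}
Call a slope \emph{flat} if its modulus is at most $\sigma_*$. If $k$ is free and $\sigma_k$ is flat, then $|\xi_{k+1}/\xi_k|=|v_k-\sigma_k|\ge\lambda$ and $\sigma_{k+1}$ is flat. In the same way, $|\zeta_k|\le\lambda^{i-1-k}$ if all indices of $I$ are free.

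Suppose that two orbits are on the same branch throughout $[e,n)$. By the mean value theorem, $d_k$ solves a linear equation whose coefficients $\bar v_k,\bar b_k$ obey the same bounds, with forcing $\bar r_k=\tau\psi(x'_k)+O(w\tau)$. Starting from any flat slope at $e$, the corresponding quantities satisfy
\begin{equation}\label{sec}
d_{k+1}=(\bar v_k-\bar\sigma_k)d_k-\bar h_k+\bar r_k,\qquad\bar h_{k+1}=\bar\sigma_{k+1}(\bar h_k-\bar r_k).
\end{equation}
Iterate the second relation forward and the first backward. If $h_e$ is formed with a flat slope, we get
\begin{equation}\label{run}
|d_k|\le C(|d_n|+|\tau|+\beta^{k-e}|h_e|)\qquad(e\le k\le n).
\end{equation}

\begin{lemma}\label{sparse}
There are $r_*>0$, an integer $n_1$ and a compact set $A'\subset[0,a_0]$ of measure at least $(1-\eta/2)a_0$ such that the following holds for small $w$ and $a\in A'$. Along any orbit in $f_a^{n_1}(D)$, the indices with $x_k\in\mathrm{supp}\,\psi$ are at least $p_0$ apart, and those with $\dist(x_k,Z)<r_*$ are at least $n_0$ apart.
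\end{lemma}

\begin{proof}
Fix $n\ge1$ and a large $m$. Take bi-infinite orbits of $\cL_a$ and $\cL_{a'}$ in $D$ with $x_0=x_0'\in Z$ and $x_n=x_n'\in Z$, such that $x_k,x_k'$ lie in the closure of one component of $\mathbb{R}\setminus Z$ for each $k\in[-m,n]$. By (\ref{sec}) and (L2),
$$|d_1-\tau|=|\bar h_0|\le\omega_-|\tau|+C(|b|/\lambda)^m.$$
Since $d_0=d_n=0$, formula (\ref{var}) on $[1,n)$, with the mean value coefficients, gives $|d_1|\le\omega_+|\tau|$. So $|\tau|\le C(|b|/\lambda)^m$. There are $O((\#Z+1)^m)$ choices of corners and components. By (L1), the closed set of $a$ for which a bi-infinite orbit of $\cL_a$ in $D$ has $x_0,x_n\in Z$ is null. Choose $A'$ disjoint from these sets for all $n<n_0$. The lemma follows by compactness.
\end{proof}

\begin{convent}
From now on, all orbits have $a\in A'$ and lie in $f_a^{n_1}(D)$. An index with $\dist(x_k,Z)<r_*$ is called \emph{close}.
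\end{convent}

A \emph{run} is an interval $[e,n)$ of free indices entered with a flat slope. Its \emph{gain} is $|\xi_n/\xi_e|$, which depends on that slope only up to a factor $C$. Its \emph{itinerary} is the list of components of $\mathbb{R}\setminus Z$ which contain the $x_k$.

\begin{lemma}\label{runcount}
The runs of length $q$ and gain at most $\Gamma$ have at most $Ke^{\nu q}\Gamma$ itineraries.
\end{lemma}

\begin{proof}
Divide $(a,x,y)$-space into cubes of a side $r$ which is very small in terms of $n_0$ and $r_*$. Consider runs of length $n_0$ starting in one cube. Their itineraries can differ only at an index which is close for all of them, so there are at most two. The runs with one itinerary have gains within a factor $C$ of a number $g$. By (\ref{sec}), their endpoints lie in a box of size $Cr\times Cr\times Cgr$, which meets at most $Cg$ cubes. Iterating, the sum of the inverse gains over all itineraries of length $q$ is at most $KC^{q/n_0}\le Ke^{\nu q}$.
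\end{proof}

\section{Chains}\label{S3}

Fix an orbit. For intervals $I=[i,m)$ and $J=[m+1,n)$ of non-zero scale, define the \emph{pivot} $\Delta=\Delta(I,J)=v_m-\sigma_m-s(J)$, where $\sigma_m$ belongs to $I$. Expansion of the determinant along row $m$ gives
\begin{equation}\label{prod}
P(i,n)=P(I)\,\Delta\,P(J).
\end{equation}

\begin{definition}
We define chains and their steps recursively. An empty interval $[i,i)$ is a \emph{chain} without steps. Let $I=[i,m)$ be a chain and $u=u(I)$.
\begin{itemize}
\item If $m$ is free, the \emph{step} after $I$ is $[m,m+1)$. Put $\delta'=\dist(x_m,Z)$.
\item If $m$ is a turn, call a tight chain $J=[m+1,n)$ \emph{open} when
$$w|\Delta(I,J)|\ge\bar cu^{-\kappa}\quad\text{and}\quad w\Delta(I,J)^2u(J)^{1+\kappa}<c.$$
If $J$ is not open but all its proper initial chains are, then $[m,n)$ is the \emph{step} after $I$, and $J$ is its \emph{interior}. Put $\delta'=w|\Delta(I,J)|$.
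\end{itemize}
The step has \emph{head} $m$, \emph{scale} $u$, \emph{gain} $|P(i,n)/P(I)|$ (with $n=m+1$ in the free case), and \emph{depth} $\delta=\max\{\delta',\bar cu^{-\kappa}\}$. It is \emph{deep} if $\delta'<\bar cu^{-\kappa}$. A step at a turn which is not deep is a \emph{block}. A chain followed by a free step or a block is again a chain. A chain is \emph{tight} if none of its steps is deep, and its \emph{initial chains} are those formed by its first steps.
\end{definition}

A chain is followed by at most one step. The steps inside an interior are not counted as steps of the outer chain. For a chain $I=[i,n)$ whose blocks have scales $u_j$ and depths $\delta_j$, put
$$R(I)=u(I)+\sum_j\frac{u_j}{\delta_j},\qquad N(I)=\sum_{k\in I}M_kU_k^2\hat\zeta_k,\qquad\hat\zeta_k=\sum_{k\le j<n}(\beta_0/\beta)^{j-k}|\zeta_j|.$$
We will see that $1/R(I)$ is the range in which the chain is nearly linear.

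\begin{lemma}\label{lin}
Let $I=[i,n)$ be a chain.
\begin{enumerate}[\rm (i)]
\item A free step has gain at least $\lambda$. A block of depth $\delta$ has gain at least $\max\{w^{(\alpha-1)/2},\delta^{-\kappa_1}\}$. In particular $R(I)\le Cu(I)^{1+\kappa}/\bar c$.
\item For $k\in I$ we have $|\xi_k/\xi_n|\le\lambda^{k-n}+Cw^{(1-\alpha)/2}$. The first term can be omitted if $[k,n)$ contains a turn. In particular $U_n=u(I)$ and $\sigma_n$ is flat.
\item $|\zeta_k|\le\lambda^{i-1-k}+e_k$ for $k\in I$, where $e_k\ge0$ and $\sum e_k=o(1)$.
\item $|s(I)-s(I')|\le Cu(I')^{-2}$ for every initial chain $I'$ of $I$.
\item Let a block have pivot $\Delta$ and interior $J$, and let $u_*$ be the scale of the last step of $J$. Then $w\Delta^2u_*^{1+\kappa}\le Cc$ and $R(J)\le Cu_*^{1+\kappa}/\bar c$. Hence $w\Delta^2R(J)=o(1)$.
\item $N(I)\le CR(I)$, and $U_k\le C\ell_kR(I)$ for every index $k$ in a block.
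\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the length. Let the last step have head $m$, scale $u$, gain $g$, pivot $\Delta$ and interior $J$, which is empty for a free step. Tildes refer to $J$, and $\zeta^-$ refers to $[i,m)$. Comparing initial values, and using (\ref{green}) and (\ref{prod}), we find
\begin{gather}
\xi_k=\xi_m\bigl(\Delta\tilde\xi_k+B(m,k)\tilde\zeta_k\bigr),\qquad\zeta_k=\frac{\tilde\zeta_k}{\xi_m\Delta}\qquad(m\le k\le n),\label{in}\\
\zeta_k=\zeta_k^-+B(k,m)\frac{\xi_k}{\xi_m}\zeta_m\qquad(i\le k<m).\label{out}
\end{gather}

(i) For a free step, use that $\sigma_m$ is flat. For a block, $g=|\Delta|u(J)\ge(c/w)^{1/2}u(J)^{\kappa_1}$ and $1/\delta\le u(J)/w$. Note that a block therefore has length at least $C^{-1}\log(1/w)$. Every turn in $I$ is the head of a block at some level of nesting, so it is at least this far from $n$.

(ii) We prove the bound with last term $Cw^{(1-\alpha)/2}(1+\beta+\dots+\beta^{k-i})$. A free step preserves it. For a block, $|\xi_k/\xi_n|\le1/g$ if $k\le m$. If $k\in J$, then $|\xi_k/\xi_n|\le|\tilde\xi_k/\tilde\xi_n|+C\beta^{k-m}/g$ by (\ref{in}).

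(iii) Before the first block we may take $e_k=0$. By (\ref{in}) and (\ref{out}), each later step changes $\zeta$ by at most $C/(u|\Delta|)$ in the $\ell^1$ norm. This is at most $C(w/\bar c)u^{\kappa-1}$ for a block, and at most $C/u$ with $u\ge w^{-1/3}$ for a free step. By (i) the sum is $o(1)$.

(iv) Formula (\ref{out}) holds for any initial chain $[i,m)$. Apply it with $k=i$, and use $\beta^{m-i}\le1/|\xi_m|$. The case $m=i$ is trivial.

(v) The last proper initial chain of $J$ is open. By (iv), its pivot is within $Cu_*^{-2}$ of $\Delta$. This gives the first bound. If the last step of $J$ is a block of depth $\delta_*$, then (v) for that block shows that its gain is at most $1/\delta_*$. So $u(J)\le u_*/\delta_*$, while $u(J)\le Cu_*$ if the last step is free. The second bound follows.

(vi) Appending the last step increases $\hat\zeta_k$ by at most $C(\beta_0/\beta)^{m-k}/(u|\Delta|)$ for $k\le m$. At a turn $k<m$, we have $M_kU_k^2\le Cw^{-\alpha}u^2$ by (ii), and $m-k\ge C^{-1}\log(1/w)$. As $\alpha$ is small, the indices $k\le m$ increase $N$ by at most $CM_mu/|\Delta|$. This is at most $Cu$ for a free step and $Cu/\delta$ for a block. For $k\in J$, (\ref{in}) gives $U_k\le Cu(1+|\Delta|\tilde U_k)$. So these indices contribute at most
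$$C\frac u\delta\bigl(1+w\Delta^2N(J)\bigr)\le C\frac u\delta(1+o(1)).$$
Similarly, tightness and induction give $\tilde U_k/\ell_k\le Cu_*^{1+\kappa}/\bar c$ for $k\in J$. Hence $U_k/\ell_k\le C(u/\delta)(1+o(1))$ on the block. In both cases the inductive constant enters only in the term $o(1)$, so the induction closes.
\end{proof}

\begin{lemma}\label{len}
A chain of scale $u$ has length at most $(u/w)^\nu$. A step of depth $\delta$ at a turn has length at most $\delta^{-\nu}$, and at most $C\log(1/w)$ if $\delta\ge w^2$.
\end{lemma}

\begin{proof}
Let $T(r)\log(1/w)$ be the greatest length of a chain whose steps have scale at most $w^{-r}$. If $J$ is open after a chain of scale $u$, then
\begin{equation}\label{smaller}
u(J)^{1+\kappa}\le w^{1/2}u^{2\kappa}.
\end{equation}
With Lemma \ref{lin}\,(i) this gives
$$T(r)\le C(1+r)+(1+3r)\,T\Bigl(\frac{2\kappa r-1/2}{1+\kappa}\Bigr),$$
where $T=0$ at negative arguments. Since $2\kappa<1+\kappa$, we get $T(r)\le\exp(C\log^2(2+r))$. The steps in the interior of a step of depth $\delta$ have scale at most $\delta^{-2}$. This follows from Lemma \ref{lin}\,(v) for a block, and from openness for a deep step. Since also $\delta\le\bar c$, the lemma follows.
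\end{proof}

\section{Comparison of orbits}\label{S4}

\subsection{Linearization along a chain}
Let $I=[i,n)$ be a chain of $x$, and let $x'$ be any orbit with $|d_{i-1}|\le4w$. Put $z=d_i-s(I)d_{i-1}$ and $\rho=|z|+|\tau|+d_{i-1}^2$. We consider the condition
\begin{enumerate}
\item[(S)] the orbits are on the same branch at every close free head of $I$.
\end{enumerate}

\begin{lemma}\label{comp}
Suppose that $\rho R(I)\le c_0$ and that {\rm(S)} holds. Then the orbits are on the same branch at every free index of $I$, and for $k\in I$,
\begin{gather}
|d_k|\le C\rho U_k+C\beta^{k-i}|d_{i-1}|,\qquad M_k|d_k|\le Cc_0,\label{c1}\\
\Bigl|\frac{d_n}{P(I)}-z\Bigr|\le|\tau|\sum_{j\in I}|\zeta_j|\psi(x_j')+Cc_0\rho+Cd_{i-1}^2,\label{c2}\\
|d_k|\le C\bigl(|d_n|+\Lambda^{n-k}|\tau|+\beta^{k-i}|d_{i-1}|\bigr).\label{c3}
\end{gather}
Condition {\rm(S)} is automatic if $d_{i-1}=0$ and $\rho u(I)\le c_0w$.
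\end{lemma}

\begin{proof}
Assume the first bound in (\ref{c1}) for all $k<j$. If $k$ lies in a block, then $\Lambda^{k-i}\ge w^{\alpha-1}$ because the block is not deep, and so $\beta^{k-i}\le w$. Lemma \ref{lin}\,(vi) gives $|d_k|\le Cc_0\ell_k$. At a free head, $|d_k|\le Cc_0<r_*/2$, and even $|d_k|<w$ in the situation of the last assertion. So for $k<j$ we have the second bound in (\ref{c1}), the claim about branches, and (\ref{rem}).

By (\ref{green}), $|P(k+1,j)|\le2U_j\hat\zeta_k$. Hence the error terms of (\ref{rem}) contribute to (\ref{var}) at most
$$CU_j\bigl(w|\tau|+N(I)\rho^2+d_{i-1}^2\bigr)\le CU_j(c_0\rho+d_{i-1}^2).$$
The terms $\tau\psi(x_k')$ contribute at most $CU_j|\tau|$. As $c_0$ is small, this closes the induction. Taking $j=n$ gives (\ref{c2}).

Next, eliminate $z$ from (\ref{var}) by means of its case $j=n$. This gives
$$|d_k|\le|d_n|+C\beta^{k-i}|d_{i-1}|+\sum_{j\in I}\mathcal G_{kj}|r_j|,$$
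where $\mathcal G_{kj}=|\xi_k\zeta_j|$ for $j\ge k$ and $\mathcal G_{kj}=\beta_0^{k-j}|\xi_j\zeta_k|$ for $j<k$. Since $U_n|\zeta_j|\le\Lambda^{n-j}$, we have $\sum_j\mathcal G_{kj}\le C\Lambda^{n-k}$. Let $y_k$ be the bracket in (\ref{c3}) plus an arbitrary positive number. Then $\beta y_k\le y_{k+1}\le y_k$, so $\mathcal G_{kj}y_j\le U_j\hat\zeta_jy_k$. By (\ref{c1}),
$$\sum_jU_j\hat\zeta_j\bigl(M_j|d_j|+w|d_{j-1}|\bigr)\le C\rho N(I)+o(1)\le Cc_0.$$
Thus $Y=\max_k|d_k|/y_k$ satisfies $Y\le C+Cc_0Y$, which proves (\ref{c3}).
\end{proof}

\begin{lemma}\label{slope}
Suppose that each of $x,x'$ has a chain ending at $n$.
\begin{enumerate}[\rm (i)]
\item Suppose that both chains have an initial chain ending at $m<n$, and that the orbits are on the same branch at the free indices of $x$ in $[m,n)$. With $M=\max_{m\le k<n}M_k$,
$$|\sigma_n-\sigma_n'|\le C\beta^{n-m}\bigl(|\sigma_m-\sigma_m'|+|d_{m-1}|\bigr)+CM^{2/3}\Bigl(|\tau|+\sum_{k=m}^n\beta_0^{n-k}|d_k|\Bigr).$$
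\item Suppose that $n$ is a turn of both orbits at the same corner, and that $J=[n+1,q)$ is a tight chain of both, with pivots $\Delta,\Delta'$. Then
$$|d_n|\le Cw\bigl(|\Delta|+|\Delta'|+|\sigma_n-\sigma_n'|\bigr)+o\bigl(|d_{n-1}|+|\tau|\bigr).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $X_k=b_k\xi_{k-1}\xi_k'-b_k'\xi'_{k-1}\xi_k$, which equals $\xi_k\xi'_k(\sigma_k-\sigma_k')$ for $k=m,n$. Then
$$X_{k+1}=b_{k+1}\bigl(X_k+(v_k'-v_k)\xi_k\xi_k'\bigr)+(b_{k+1}-b'_{k+1})\xi_{k+1}\xi_k'.$$
We have $|v_k-v_k'|\le C(M_k|d_k|+|d_{k-1}|+|\tau|)$ and $|b_k-b_k'|\le C(|d_k|+|d_{k-1}|+|\tau|)$. Sum the recursion and use Lemma \ref{lin}\,(ii), which also gives $M_k|\xi_k/\xi_n|\le CM^{2/3}$.

(ii) The same computation, made backward with the bounded sequences $\zeta,\zeta'$ of $J$, gives
$$|s(J)-s'(J)|\le C\sum_{k\in J}\beta^{k-n}\bigl(|v_k-v_k'|+|b_k-b_k'|\bigr).$$
Put $E=|d_n|+|d_{n-1}|+|\tau|$. Then $|d_k|\le C\Lambda^{k-n}E$, and $|W_w'(x_k)-W_w'(x_k')|\le C|d_k|/\ell_k$. So the sum is at most $CE\sum(\beta\Lambda)^{k-n}/\ell_k$. Here $\ell_k\ge w$, and by tightness $\ell_k/w\to\infty$ for each fixed $k-n$. Thus $w|s(J)-s'(J)|=o(E)$.

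If $|W_w'(x_n)|>1+|b|$, then $|\Delta|\ge1/C$ and the claim follows from $|d_n|\le4w$. Otherwise $|W_w'(x_n)-W_w'(x_n')|\ge|d_n|/(Cw)$, because $1+|b|<L$ and $\phi>0$ on $(-1,1)$. Now subtract the two pivots.
\end{proof}

\subsection{The probability of a deep step}
Let $I=[0,m)$ be a chain of $x$. We say that $(x,x')$ is \emph{transverse} for $I$, with coordinate $t$, in each of the following cases.
\begin{enumerate}
\item[(T1)] $t=x_0$, and $\tau=d_{-1}=0$.
\item[(T2)] $t=a$, the index $-1$ is a turn of both orbits at the same corner, and
$$|d_0-s(I)d_{-1}-\tau|+d_{-1}^2/w\le(\omega_-+2\omega_0)|\tau|+Cc\,u(I)^{-1-\kappa}.$$
\end{enumerate}
By Lemma \ref{lin}\,(iv), the pair is then transverse for all initial chains of $I$, after one enlargement of $C$.

\begin{lemma}\label{one}
Let $(x,x')$ be transverse for $I$, with {\rm(S)} and $|t'-t|R(I)\le c_0/4$. Suppose that $[0,m)$ is also a chain of $x'$, and that the two chains are followed by steps of equal length, at the same corner, with depths at most $\delta$. Suppose that these steps are both at turns, or both free and deep. Then $|t'-t|\le C\delta/u(I)$.
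\end{lemma}

\begin{proof}
Put $u=u(I)$ and $e=cu^{-1-\kappa}$. Then $e\le\delta/u$ and $eR(I)=o(1)$. Since $\rho\le3|t'-t|+Ce$, Lemma \ref{comp} applies. In case (T2), Lemmas \ref{sparse} and \ref{lin}\,(iii) give $\sum|\zeta_j|\psi(x_j')\le\omega_++o(1)$. In both cases (\ref{c2}) yields
$$|d_m|/u\ge\omega_0|t'-t|-Ce.$$
For deep free steps, $|d_m|\le2\delta$. At a turn, Lemma \ref{slope}, (\ref{c1}) and $\beta^m|d_{-1}|\le4w/u\le\delta$ give $|d_m|\le C\delta+o(\rho u)$.
\end{proof}

Consider a chain $I=[0,m)$ followed by one more step. Call a step \emph{marked} if it is at a turn, or if it is the last one and is deep. The \emph{code} consists of the following data:
\begin{itemize}
\item the number of steps, which of them have close heads, and which are marked;
\item for each close head, its corner, its side, and whether it is a turn;
\item for each marked step, its length and the dyadic ranges of its scale and depth.
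\end{itemize}
Two orbits with one code have the same heads and satisfy (S).

\begin{lemma}\label{cover}
There are at most $(u/w)^{C\nu}$ codes with $u\le u(I)<2u$. Let $\mathcal X$ be a set of orbits with one such code, all pairs of which are transverse for $I$ with the same coordinate $t$.
\begin{enumerate}[\rm (i)]
\item If $t$ varies by at most $C/u$, then $\mathcal X$ splits into at most $(u/w)^{\nu}$ sets in which $|t'-t|(R(I)+u/\delta)\le c_0^2$. Here $\delta$ is the depth of the last step if it is marked, and $\delta=1$ otherwise.
\item If the marked steps have depths $\delta_1,\dots,\delta_l$ with $l\ge1$, then the values of $t$ form a set of outer measure at most $(\delta_1\cdots\delta_l)^{\kappa_1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $C\log2u$ steps, of which $l\le C+C\log u/\log(1/w)$ are marked. By Lemma \ref{sparse}, at most $Cn_0^{-1}\log2u+2l+1$ heads are close. So the positions and labels of the close heads, and the dyadic ranges of the marked scales, can be chosen in at most $(u/w)^\nu$ ways. These ranges give upper bounds $g$ for the gains of the blocks of $I$, with product at most $Cu^2$. By Lemmas \ref{lin}\,(i) and \ref{len}, the length and the dyadic depth of such a block have at most $g^{C\nu}$ values. The last step adds a factor $(u/w)^{C\nu}$. This proves the first assertion.

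Let $u_j$ be the scale of the $j$th marked step, and put
$$R_j=u_j+\sum_{i<j}u_i/\delta_i,\qquad R_j^+=R_j+u_j/\delta_j.$$
The code determines these up to a factor $4$. By Lemma \ref{one}, the values of $t$ in an interval of length $1/R_j$ are covered by $K$ intervals of length $1/R_j^+$.

(i) It follows that the values in an interval of length $1/(u+R_j)$ are covered by $K$ intervals of length $1/(u+R_j^+)$. Since $R_1\le2u$ and $R_{j+1}\le R_j^++2u$, a total of $K^{l+1}\le(u/w)^\nu$ sets suffices.

(ii) Since $R_{j+1}\ge R_j^+$, the measure is at most $K^{l+1}\prod R_j/R_j^+$. Put $\varrho_j=R_j/u_j$, so that $\varrho_1=1$. For $j<l$, Lemma \ref{lin}\,(i) gives
$$\varrho_{j+1}\le1+\delta_j^{\kappa_1}R_j^+/u_j\le2\delta_j^{\kappa_1}R_j^+/u_j.$$
Thus $R_j/R_j^+\le2\delta_j^{\kappa_1}\varrho_j/\varrho_{j+1}$, while $R_l/R_l^+\le\delta_l\varrho_l$. The product telescopes, and the constants are absorbed because $\delta_j=o(1)$.
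\end{proof}

\section{Counting folds}\label{S5}

The \emph{quality} of a chain is $Q(I)=u(I)\Lambda^{\gamma|I|}$. Note that $Q(I)\ge u(I)^{1+\gamma}$. A \emph{state} is an orbit with a chain $I=[i,0)$ such that $0$ is a turn. We shift indices freely.

\begin{definition}
A set of states is \emph{$\eps$-coherent} if they are all at the same corner and any two of them satisfy
\begin{align*}
|h_0|&\le\eps+(\omega_-+\omega_0)|\tau|+d_0^2/w,\\
w|\sigma_0-\sigma_0'|&\le\sqrt{w\eps}+w^{1/4}(|\tau|+|d_0|).
\end{align*}
\end{definition}

The next lemma says that, up to an error $\eps$, such a set behaves like a single fold moving with the parameter.

\begin{lemma}\label{head}
Suppose that two states of an $\eps$-coherent set both have a tight chain $J=[1,q)$. Let $\delta\ge\max\{w|\Delta|,w|\Delta'|,\sqrt{w\eps}\}$ and $z=d_1-s(J)d_0$. Then $|d_0|\le C\delta+o(|\tau|)$ and
$$|z-\tau|+d_0^2/w\le(\omega_-+2\omega_0)|\tau|+C\delta^2/w.$$
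\end{lemma}

\begin{proof}
The first bound is trivial if $\eps\ge w$. Otherwise $\eps\le\delta$, and it follows from Lemma \ref{slope}\,(ii) and $|d_{-1}|\le C(|h_0|+|d_0|)$. As $|d_0|\le4w$, it implies $d_0^2/w\le C\delta^2/w+o(|\tau|)$. Now use (\ref{rem}), $\psi(x_0')=1$ and the identity
\begin{equation}\label{zz}
z=\Delta d_0-h_0+r_0.\qedhere
\end{equation}
\end{proof}

\begin{proposition}\label{count}
There is a constant $K_0$, independent of $w$, with the following property. Let $0<\eps\le c$. The states with $Q(I)\ge1/\eps$ whose parameters lie in a given interval of length at most $\eps^{\theta_1}$ can be divided into at most $K_0\eps^{-\theta}$ sets which are $\eps$-coherent.
\end{proposition}

\begin{proof}
We may assume the assertion for all $\eps'\in[2\eps,c]$.

\smallskip\noindent\emph{Step 1: removing the distant past.}
If $I$ has a block, let $m$ be the head of the last one. Then $I'=[m+1,0)$ is a chain, consisting of the interior of the block and a run. If $Q(I')\ge1/\eps$ or $\eps\ge w$, replace $I$ by $I'$ and repeat. A replacement changes $\sigma_0$ by
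$$\Bigl|\frac{B(m,0)\xi_m}{\xi_0P(I')}\Bigr|=o(1/Q(I')),$$
and divides the quality by at least $2$. So the total change in $w\sigma_0$, and hence in $h_0$, is $o(\min\{\eps,w\})$. It therefore suffices to prove the two coherence inequalities for the reduced states with $\eps/4$ in place of $\eps$.

\smallskip\noindent\emph{Step 2: a general estimate.}
Take two states at the same corner which have a common head $m=-n$, and which are on the same branch at the free indices of $[m,0)$. Put $M=\max_{m\le k<0}M_k$ and $H=|\xi_0/\xi_m|$. Suppose that, for some $E$ and all $k\in[m,0)$,
\begin{equation}\label{hyp}
\begin{split}
|d_k|&\le C\bigl(|d_0|+\Lambda^{-k}|\tau|+\beta^{k-m}E\bigr),\\
M_kd_k^2&\le C\bigl(M_kd_0^2+c_0\Lambda^{-k}|\tau|+M\beta^{2(k-m)}E^2\bigr).
\end{split}
\end{equation}
Insert (\ref{rem}) in (\ref{wr}). By Lemmas \ref{sparse} and \ref{lin}\,(ii), the terms $\tau\psi(x'_k)$ contribute at most $(\omega_-+o(1))|\tau|$ to $h_0$. For the other terms use $\beta\Lambda<1$, $M_k|\xi_k/\xi_0|\le Cw^{-2/3}$ and $|\xi_k/\xi_0|\le\min\{1,C\Lambda^{k-m}/H\}$. Together with Lemma \ref{slope}\,(i), this gives
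\begin{align}
|h_0|&\le(\omega_-+\omega_0/2)|\tau|+o(d_0^2/w)+C\frac{\beta^n}H\bigl(|h_m|+ME^2+wd_{m-1}^2\bigr),\label{g1}\\
w|\sigma_0-\sigma_0'|&\le Cw^{1/3}(|\tau|+|d_0|)+C\beta^nw\bigl(|\sigma_m-\sigma_m'|+ME+|d_{m-1}|\bigr).\label{g2}
\end{align}

\smallskip\noindent\emph{Step 3: reduced states without a block.}
Here $I$ is a run. Suppose first that $Q(I)\ge1/\eps$. Let $[-n,0)$ be its shortest final segment with $H\Lambda^{\gamma n}\ge1/\eps$. Then $H\le C\eps^{-\theta_1}$, and $n$ is comparable to $\log(1/\eps)$. Sort the states by $n$, the itinerary of this segment and the corner at $0$. By Lemma \ref{runcount} there are at most $K\eps^{-\theta}$ classes. In one class, (\ref{run}) gives (\ref{hyp}) with $E=M=1$. Since $\beta^n/H=o(\eps)$ and $\beta^n=o(\sqrt\eps)$, the required inequalities follow from (\ref{g1}) and (\ref{g2}).

If $Q(I)<1/\eps$, then $\eps\ge w$ and $I$ begins with the interior of a block. Use the whole run, and record also the corner at the preceding turn. The count is the same. Now $|d_{m-1}|,|h_m|\le Cw$ and $\beta^n=o(1)$, so the argument applies with $E=w$.

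We take $K_0$ to be twice the constant obtained in this step.

\smallskip\noindent\emph{Step 4: sorting the reduced states with a block.}
Now $\eps<w$. The chain consists of a chain $I^-=[i,m)$, a block $[m,e)$ with interior $J$, pivot $\Delta$, depth $\delta$ and gain $g$, and a run $[e,0)$ of gain $\Gamma$. Put $n=-m$, $U=u(J)$ and $H=g\Gamma$, and let $u_*$ be the scale of the last step of $J$. Since $Q(I')<1/\eps$,
\begin{equation}\label{size}
\Lambda^n\le C/\eps,\qquad U\Gamma\le C\eps^{-\theta_1},\qquad w\Delta^2\ge cU^{-2}\ge\eps^{\alpha+2\theta_1}/C.
\end{equation}
The \emph{type} of the state consists of $m$, $e$ and the dyadic ranges of $U,u_*,\delta,\Gamma$. For each $n$ there are at most $n^C$ types. Fix a type, and set
$$\eps'=\min\bigl\{\eps\Lambda^{\gamma n}\sup H,\ \inf w\Delta^2\bigr\},$$
the supremum and the infimum being taken over the type. Then $2\eps\le\eps'\le c$. We have $Q(I^-)\ge1/(\eps H\Lambda^{\gamma n})$. Since the block is not deep, we also have $Q(I^-)\ge u(I^-)^2\ge(\bar c/\delta)^2\ge4/(w\Delta^2)$. Thus $Q(I^-)\ge1/\eps'$. By induction, the states $(x,I^-)$ fall into at most $K_0\eps'^{-\theta}$ sets which are $\eps'$-coherent. We subdivide each of them three times.

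First, by Lemma \ref{head}, any pair satisfies $|d_m|\le C\delta+o(|\tau|)$. Sorting by the position of $x_m$ modulo a large multiple of $\sup\delta$, we obtain $C$ classes in which
\begin{equation}\label{alt}
|d_m|\le\delta/C_1\quad\text{if }|\tau|\le\delta,\qquad|d_m|\le C|\tau|\quad\text{if }|\tau|>\delta,
\end{equation}
where $C_1$ is a large constant.

Second, by Lemmas \ref{head} and \ref{lin}\,(v), all pairs satisfy (T2) for $J$. Also $|\tau|\le C/u_*$ by (\ref{size}). Apply Lemma \ref{cover}\,(i) to $J$, viewed as a chain followed by its last step. As in the proof of Lemma \ref{lin}\,(v), the quantity controlled there is at least $R(J)/C$. We get at most $(U/w)^{C\nu}$ classes in which (S) holds for $J$ and $|\tau|R(J)\le c_0/4$. Since $\rho\le3|\tau|+Cw\Delta^2$ and $w\Delta^2R(J)=o(1)$, Lemma \ref{comp} applies to $J$.

Third, we sort by the itinerary of the run and the corner at $0$.

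\smallskip\noindent\emph{Step 5: the resulting classes are coherent.}
Let $\tilde h_e$ be formed with the slope of $J$. By (\ref{c1}), $|r_k|\le C|\tau|+Cc_0(|d_k|+|d_{k-1}|)$ on $J$. So (\ref{wr}) and (\ref{c3}) give
$$|\tilde h_e|\le C\bigl(c_0|d_e|+|\tau|+\beta^{e-m}|d_m|\bigr).$$
Insert this in (\ref{run}), first with $k=e$ in order to absorb $c_0|d_e|$. We obtain
\begin{equation}\label{onrun}
|d_k|\le C\bigl(|d_0|+|\tau|+\beta^{k-m}|d_m|\bigr)\qquad(e\le k\le0).
\end{equation}
With (\ref{c3}), and $M_k|d_k|\le Cc_0$ on $J$, this proves (\ref{hyp}) for $E=|d_m|$.

We claim that
\begin{equation}\label{dm}
|d_m|\le C\Bigl(\frac{|d_0|}g+\frac{|\tau|+\eps'}{|\Delta|}\Bigr),\qquad\frac{d_m^2}w\le C\Bigl(\frac{d_0^2}w+|\tau|+\eps'\Bigr).
\end{equation}
If $|\tau|>\delta$, this follows from (\ref{alt}) and $|d_m|\le4w$. Otherwise, (\ref{c2}) gives $|z|\le|d_e|/U+C(|\tau|+d_m^2)+Cc_0|z|$. So (\ref{zz}) at the index $m$ yields
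$$|\Delta||d_m|\le C\bigl(|d_e|/U+|\tau|+\eps'+d_m^2/w\bigr).$$
By (\ref{alt}), $d_m^2/w\le|\Delta||d_m|/C_1$, so the last term can be absorbed. Using (\ref{onrun}) and $g=|\Delta|U\ge w^{-1/3}$, we get the first bound in (\ref{dm}). The second follows from the first and $|d_m|\le w|\Delta|$.

Recall that $|d_{m-1}|\le C(|h_m|+|d_m|)$ and $\eps'\le C\eps H\Lambda^{\gamma n}$, and that $n\ge C^{-1}\log(1/w)$. By (\ref{dm}), the last term of (\ref{g1}) is at most
$$C\frac{\beta^n}H\bigl(\eps'+|\tau|+d_0^2/w\bigr)=o\bigl(\eps+|\tau|+d_0^2/w\bigr).$$
Moreover $1/|\Delta|\le\Lambda^n/g$ and $\eps'/|\Delta|\le\sqrt{w\eps'}$. Hence the last term of (\ref{g2}) is at most
$$C\beta^n\sqrt{w\eps'}+o\bigl(w^{1/4}(|\tau|+|d_0|)\bigr).$$
Here $\beta^n\sqrt{w\eps'}=o(\sqrt{w\eps})$, because $H\le C\Lambda^n$ and $\beta^2\Lambda^{1+\gamma}<1$. This proves the required inequalities.

\smallskip\noindent\emph{Step 6: the number of classes.}
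By Step 4 and Lemma \ref{runcount}, one type produces at most $K_0\Lambda^{C\nu n}\eps'^{-\theta}\Gamma$ classes. We have $\Gamma\le H\le C(H\Lambda^{\gamma n})^{\theta_1}$ and $(w\Delta^2)^{-\theta}\le U/c$. With (\ref{size}), this gives
$$\eps'^{-\theta}\Gamma\le C\eps^{-\theta}\Lambda^{-(\theta-\theta_1)n}+C\eps^{-\theta_1-\alpha}.$$
Sum over the types, using $n\ge C^{-1}\log(1/w)$ and $\Lambda^n\le C/\eps$. As $\alpha$ and $\nu$ are small, the total is $o(K_0\eps^{-\theta})$. Together with Step 3, this closes the induction.
\end{proof}

\section{Proof of Theorem \ref{thmA} and Corollaries \ref{corB} and \ref{corC}}\label{S6}

Call $a\in A'$ \emph{bad} if some orbit of $f_a$ has a chain $I$ ending at a turn, and an open chain $J$ after that turn, such that $J$ is followed by a deep step. Call $a$ \emph{good} otherwise.

\begin{proposition}\label{excl}
The bad parameters have outer measure $o(1)$. For a good parameter, every chain is followed by a step.
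\end{proposition}

\begin{proof}
Consider the configurations above with $u\le u(J)<2u$, where $u=2^j\ge1$, and put $\eps=cu^{-1-\kappa}$. Since $J$ is open, $w\Delta^2<\eps$ and
$$Q(I)\ge u(I)^2\ge\bar c^2/(w\Delta)^2\ge1/\eps.$$
Divide $[0,a_0]$ into intervals of length at most $\sqrt c/u\le\eps^{\theta_1}$. In each of them, apply Proposition \ref{count} and sort by the length of $J$. By Lemma \ref{head} with $\delta=\sqrt{w\eps}$, all pairs in one class satisfy (T2) for $J$. By Lemma \ref{cover}\,(i), the parameters of the class are covered by $(u/w)^{C\nu}$ intervals of length $\bar cu^{-1-\kappa}$. With Lemma \ref{len}, the total measure is at most
$$\frac{Cu}{\sqrt c}\cdot K_0\eps^{-\theta}\cdot(u/w)^{C\nu}\cdot\bar cu^{-1-\kappa}\le w^{\alpha(1/2-\theta)-C\nu}\,u^{2\theta-\kappa+C\nu}.$$
The sum over $j$ is $o(1)$.

For the second assertion, we use induction on $\lfloor\log_\lambda u(I)\rfloor$. Only a chain $I$ ending at a turn needs an argument. Start with $J$ empty. If $J$ is open, then $u(J)\le u(I)/\lambda$ by (\ref{smaller}), so $J$ is followed by a step. This step is not deep because $a$ is good. Hence $J$ extends to a tight chain of at least $\lambda$ times its scale. After finitely many extensions, $J$ is no longer open.
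\end{proof}

\begin{proposition}\label{expo}
For a good parameter, all points of $f_a^{n_1}(D)$ outside a set of area $o(1)$ satisfy
$$\chi(p):=\limsup_{n\to\infty}\frac1n\log\|Df_a^n(p)\|\ge(1-C\sqrt\nu)\log\lambda.$$
\end{proposition}

\begin{proof}
By Fubini's theorem we may fix $x_{-1}$ and vary $t=x_0$, so that (T1) holds. We follow the steps from the index $0$. They continue forever unless a deep step occurs at a turn.

First discard the points which have a step at a turn, of scale $u$, such that the product of its depth and the depths of the earlier blocks is less than $(u/w)^{-\sqrt\nu}$. By Lemma \ref{cover}\,(ii), they have measure at most
$$\sum_{u=2^j}(u/w)^{C\nu-\kappa_1\sqrt\nu/2}=o(1).$$
This removes all deep steps at turns, since $\bar cu^{-\kappa}<(u/w)^{-\sqrt\nu}$. For the remaining points, the blocks with heads before $n$ satisfy $\sum\log(1/\delta_j)\le\sqrt\nu\log(\Lambda^n/w)$. Each block has depth at most $Cw$. By Lemma \ref{len}, the blocks of depth at least $w^2$ therefore cover a set of indices of upper density at most $C\sqrt\nu$.

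It remains to treat the blocks of depth less than $w^2$. Call a block of scale $u$ and depth $\delta$ \emph{exposed} if the preceding chain has $R(I)\le u\delta^{\kappa_1/2-1}$. Fix an interval of indices and $\delta\le w^2$. Consider the points for which this interval is an exposed block with depth in $(\delta/2,\delta]$. Around such a point take the interval of radius $c_0^2\delta^{1-\kappa_1/2}/u$. There (S) is automatic, and Lemma \ref{one} confines all such points to a subinterval of length $C\delta/u$. By the Vitali covering lemma, they form a set of measure at most $K\delta^{\kappa_1/2}$.

Suppose that the $l$th block is not exposed. Then there is $j<l$ with
$$u_j/\delta_j>2^{j-l-1}u_l\delta_l^{\kappa_1/2-1}.$$
By Lemma \ref{lin}\,(i), $H=u_l/u_j$ satisfies $2^{j-l-1}H\ge H^{3/4}\ge\delta_j^{-\kappa_1/2}H^{1/4}$. It follows that $\delta_j\le\delta_lH^{-1/4}$. Repeating the argument, we reach an exposed block $j$ which satisfies the same inequality. The steps from the $j$th block up to the head of the $l$th have total gain at most $\delta_j^{-4}$. By Lemmas \ref{lin}\,(i) and \ref{len}, the $l$th block ends within $\delta_j^{-C\nu}$ indices of the head of the $j$th.

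Consequently, for each index $k$, the points for which $k$ lies in a block of depth less than $w^2$ have measure at most
$$\sum_{\delta=2^{-j}w^2}K\delta^{\kappa_1/2-C\nu}=o(1).$$
By Fatou's lemma, these indices have lower density at most $\nu$ outside a set of measure $o(1)$. For the points that remain, there are infinitely many $n$ such that at least $(1-C\sqrt\nu)n$ free steps occur before $n$. Each has gain at least $\lambda$, and blocks have gain at least $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Lemma \ref{sparse} and Proposition \ref{excl}, there is a set $A$ of good parameters of measure at least $(1-\eta)a_0$. Let $a\in A$. Since $n_1$ does not depend on $w$, the conclusion of Proposition \ref{expo} holds on $D$ outside a set of area $o(1)$.

Burguet \cite[Theorem 1]{Bu} proved the following for any $C^\infty$ diffeomorphism of a compact surface: Lebesgue almost every point $p$ with $\chi(p)>0$ lies in the basin of an ergodic SRB measure $\mu$ with $\chi(\mu)=\chi(p)$. We apply this after extending $f_a$ from a large disk to a diffeomorphism of the sphere. It gives the measures, and the bound on $\chi(\mu)$ if $\nu$ is small.

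The entropy of $\mu$ equals $\chi(\mu)$ by \cite{LS}. Its other exponent is $\chi^-=\log|b|-\chi(\mu)+o(1)$. Young's formula \cite{Yo} now gives
$$\dim_H\mu=h(\mu)\Bigl(\frac1{\chi(\mu)}+\frac1{|\chi^-|}\Bigr)=1+\frac{\chi(\mu)}{\chi(\mu)-\log|b|}+o(1).$$
This is increasing in $\chi(\mu)$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Take $W(y)=1-1.7|y|$, $b=-1/2$, $\lambda=1.32$ and $\Lambda=1.96$. Then (L1) holds. Let $D$ be the triangle with vertices
$$(0,1.36),\qquad(1.38,-1.32),\qquad(-1.34,-0.56).$$
Their images under $\cL_0$ are $(1.36,-1.312)$, $(-1.32,-0.554)$ and $(-0.56,-0.622)$. The segment $D\cap\{y=0\}$ lies in $-0.95\le x\le0.71$, so its image lies in $\{0\}\times[0.525,1.355]$. All these points are interior to $D$. By convexity, $\cL_0(D)\subset\mathrm{Int}\,D$.

Consider a bi-infinite orbit in $D$ with $x_0=0$. Then $x_1\ge0.525$. If $x_2=0$, then successively $x_1=10/17$, $x_{-1}=-14/17$, $x_{-2}=0.8$ and $x_{-3}<-0.92$. This is impossible, since $(x_{-3},x_{-2})\notin D$. By compactness, the spacing in (L2) holds with $p_0=3$ when $\mathrm{supp}\,\psi$ is small. Moreover $\omega_+<0.78$ and $\omega_-<0.06$. So the family is admissible, and
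$$1+\frac{\log1.32}{\log2.64}>1.285.$$
Fix a small $w$. Approximate $W_w$ and $\psi$ by polynomials $P_0$ and $P_1$ in the $C^2$ norm on $[-3,3]$. Near $D$, the resulting H\'enon family agrees with a $w$-smoothing, so Theorem \ref{thmA} applies. Finally, $a_0$ and $w$ can be taken arbitrarily small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
For large $L$, take $W$ with at most $5L$ corners and $W([-2,2])\subset[0,1]$. Let
$$\psi\equiv1,\quad b=\frac1{L+2},\quad\lambda=L-1,\quad\Lambda=L+1,\quad p_0=1,\quad D=[-3,3]\times[-2,2].$$
This family is admissible, and $\log\lambda/\log(\lambda/b)\to1/2$ as $L\to\infty$. Fix $L$, $\eta$ and $w$ so that the dimension bound of Theorem \ref{thmA} exceeds $d$. Let $\{f_a\}$ be the $w$-smoothing with $G=0$.

Let $\{g_a=(g_a^1,g_a^2)\}$ be a $C^\infty$ family which is $C^3$ close to $\{f_a\}$ on a large disk. The change of coordinates $(x,y)\mapsto(x,g_a^1(x,y))$ brings it to the form $(x,y)\mapsto(y,\tilde F_a(x,y))$, where $\tilde F$ is $C^2$ close to $F$. Near $D$ this family agrees with a $w$-smoothing, and Theorem \ref{thmA} applies to it.
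\end{proof}

\end{document}
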